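# Derivation of the effective viscosity of semi-dilute fibre suspensions by simultaneous homogenization and dimension reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a random suspension of rigid fibres of length $1$ and radius $a\ll1$ in a Stokes fluid, with number density $n$ and volume fraction $\phi=\pi na^2$. In the semi-dilute regime $1\ll n\ll 1/a$ the stress carried by the fibres can be much larger than that of the fluid. Batchelor, and more precisely Shaqfeh and Fredrickson, predicted that it has the coefficient $\pi n/\big(3[\ln(1/\phi)+\ln\ln(1/\phi)+\mathrm{const}]\big)$. We prove this law for $n\gg\ln(1/a)$, for weakly correlated fibres with an arbitrary distribution of orientations, and we identify the constant.

The law follows from an effective medium formula whose error estimate holds uniformly from the dilute to the semi-dilute regime. The proof reduces the fibres to segments and homogenizes them in one step, by matching variational bounds.

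## 1 Introduction

Suspensions of slender fibres occur in paper making, in the moulding of reinforced plastics and in biological fluids. Even a very small volume fraction of fibres can multiply the extensional viscosity. The flow around the single fibres cannot be resolved in practice, so simulations rely on effective laws. Such a law involves two limit processes: each fibre is reduced to a segment, and a large number of fibres is averaged.

Let $E$ be the mean strain rate and $p$ the direction of a fibre. If the reduction is carried out first, slender-body theory [2] gives an additional dissipation equal to $\pi n/(6\ln(1/a))$ times the mean of $(p\cdot Ep)^2$. Batchelor [3] argued with a cell model for parallel fibres that for $n\gg 1$ the fibre length in the logarithm must be replaced by the fibre spacing. Shaqfeh and Fredrickson [17] attributed this to hydrodynamic screening. By a formal resummation of multiple reflections they obtained the coefficient

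$$\frac{\pi n}{3\,[\ln(1/\phi)+\ln\ln(1/\phi)+\mathrm{const}]}.\tag{1}$$

This is a standard constitutive law for fibre suspensions. To our knowledge, not even its leading term has been derived rigorously.

In this paper we prove (1), including the double logarithm and the constant. In a related setting, Gahn, Jäger and Neuss-Radu [7] treat a thin periodic elastic layer in a Stokes fluid by performing dimension reduction and homogenization together. They use test fields which have the reduced kinematics in the solid and are cut off in the fluid. They control these fields by extensions and divergence corrections, built cell by cell, with explicit dependence on the thickness.

Our upper bound uses similar constructions for a random solid of codimension two, where the cut-off becomes logarithmic, as for small holes [1]. Since the effective viscosity diverges, we replace two-scale compactness by upper and lower variational bounds.

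The closest rigorous results concern particles of fixed shape. The effective viscosity of random suspensions is constructed in [5]. Einstein's formula and its corrections are justified in [6, 9, 11, 15], and second-order models for non-spherical particles in [4]. In these expansions the particle stress is a small perturbation. Slender-body limits for a fixed number of filaments are proved in [12, 14], and flow through a thin truss is homogenized in [10]. Screening for scalar problems with spheres is studied in [16]. The effective medium used below is the one suggested by [17]. Our lower bound truncates an expansion in polynomials of the point process, in the spirit of the resolvent method of [13].

The microscopic model is formulated in Section 2. Section 3 contains the effective model and the main result, Theorem 2. A priori estimates are derived in Section 4. The upper and lower bounds are proved in Sections 5 and 6, and the explicit law in Section 7. Section 8 discusses the result. The extension operator is constructed in Appendix A, and the probabilistic tools are proved in Appendix B.

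## 2 Microscopic model

### 2.1 The microscopic geometry

Let $I=(-\frac12,\frac12)$. The fibre with label $z=(x,p)\in\mathbb R^3\times S^2$ is
$$B_z=\{x+sp+y:\ s\in I,\ y\perp p,\ |y|<a\}.$$
The labels form a stationary ergodic simple point process $\omega$ with intensity $d\nu=n\,dx\,d\varpi(p)$. Here $\varpi$ is an arbitrary probability measure on $S^2$.

Let $g_m$ be the density of the $m$-th factorial moment measure of $\omega$ with respect to $\nu^{\otimes m}$. The truncated correlation functions $c_m$ are defined by
$$g_m=\sum_{\mathcal P}\prod_{J\in\mathcal P}c_{|J|}(z_J),$$
where $\mathcal P$ runs over the partitions of $\{1,\dots,m\}$. In particular $g_1=c_1=1$.

**Notations.** We write $\|\cdot\|$ for $L^2$-norms and $\langle\cdot,\cdot\rangle$ for $L^2$-products and duality pairings. Functions on $I$ are extended by zero, and $\hat h(q)=\int h(s)e^{-iqs}ds$. The constants $C,c>0$ are universal.

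### 2.2 The microscopic problem

The fluid has viscosity $1$. Let $E$ be symmetric and trace-free, and let $D(w)$ denote the symmetric gradient. A random field $w\in H^1_{\rm loc}(\mathbb R^3)^3$ is *admissible* if $\nabla w$ is stationary and square integrable with mean zero, and
$$\nabla\cdot w=0\ \text{ in }\mathbb R^3,\qquad D(w)+E=0\ \text{ in }B_z\text{ for all }z\in\omega .$$
The effective viscosity is the quadratic form
$$\inf_w 2\,\mathbb E|D(w)+E|^2=2|E|^2+\mathcal D(E),\qquad \mathcal D(E):=\inf_w\mathbb E|\nabla w|^2 .$$
This is the usual cell problem for force-free and torque-free rigid particles, see [5, 6].

**Assumptions on the data.**

- **(A1)** We have $0<n\le1/a$, and $a$ is smaller than a universal constant. Distinct fibres have distance at least $a$.
- **(A2)** There is $\theta\in[0,1]$ such that for $1\le j<m\le6$, uniformly in the free variables,
$$g_m\le1+\theta,\qquad \int|c_m|\,d\nu(z_1)\cdots d\nu(z_j)\le\theta .$$
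- **(A3)** For $m\le 6$, $c_m$ decays faster than every power of the diameter of $\{x_1,\dots,x_m\}$. This is used only qualitatively.

**Remark 1.** The standard hard-core model satisfies the assumptions with $\theta\le Cna$ when $na$ is small. Take a Poisson process with intensity $d\nu_0=n_0\,dx\,d\varpi_0$ and $n_0a$ small. Put $b(z,z')=1$ if $\operatorname{dist}(B_z,B_{z'})<a$, and $b=0$ otherwise. Delete each fibre $z$ with $b(z,z')=1$ for some other fibre $z'$.

We have $\theta_0:=\sup_z\int b(z,\cdot)\,d\nu_0\le Cn_0a$. With $\beta_J=\int\prod_{i\in J}b(z,z_i)\,d\nu_0(z)$, the new intensity is $e^{-\beta_{\{1\}}}\nu_0$, and
$$g_m=\prod_{i<j}\big(1-b(z_i,z_j)\big)\prod_{|J|\ge2}\exp\big((-1)^{|J|}\beta_J\big).$$
Write each exponential as $1+O(\beta_J)$ and multiply out. Then $c_m$ is the sum of those terms which connect all $m$ points. Each term is bounded by an integral of a product of factors $b$ over the edges of a connected graph, with one auxiliary vertex for each $J$ that occurs. Keeping only a spanning forest rooted at the free variables gives (A2) with $\theta=C\theta_0$. The range is finite, which gives (A3) and ergodicity. For isotropic or parallel fibres we have $\varpi=\varpi_0$.

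## 3 Statement of the main results

### 3.1 The effective model

We define a logarithm $\Lambda$, a friction coefficient $\zeta$ and an inverse screening length $\kappa$ by
$$\Lambda=\min\Big\{\ln\frac1a,\ \frac12\ln\frac1\phi+\frac12\ln\ln\frac1\phi\Big\},\qquad\zeta=\frac{2\pi}\Lambda,\qquad\kappa=\max\{1,\sqrt{n\zeta}\}.$$
The minimum is attained by the second entry exactly when $\pi n\ge\ln(1/\phi)$. In this case $\kappa^2=n\zeta$ and $\ln(2/(a\kappa))=\Lambda+o(1)$ as $a\to0$. Otherwise $\kappa\le C$. In both cases
$$\ln\frac1{a\kappa}=\Lambda+O(1),\qquad\Lambda\le\ln\frac1a\le3\Lambda,\qquad n\le\kappa^2\Lambda.\tag{2}$$

*The reduced fibre.* For $s\in I$ let $T_zu(s)$ be the mean of $u$ over the circle $\{x+sp+y:\ y\perp p,\ |y|=a\}$. The adjoint $T_z^*h$ spreads a line force $h\in L^2(I)^3$ over the lateral surface. For $x=0$ its Fourier transform is $\hat h(k\cdot p)J_0(a|k\times p|)$, with the Bessel function $J_0$.

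Let $\Pi_p$ be the orthogonal projection of $L^2(I)^3$ onto the complement of the rigid motions $s\mapsto b_1+s\,b_2\times p$. Every admissible $w$ satisfies
$$\Pi_pT_zw=U_p\quad\text{for }z\in\omega,\qquad U_p(s):=-(p\cdot Ep)\,s\,p.\tag{3}$$
The friction matrix $Z_p=\zeta(2\,\mathrm{Id}-p\otimes p)$ commutes with $\Pi_p$.

*The homogenized medium.* We set
$$A_z=T_z^*Z_p\Pi_pT_z,\qquad K=\int A_z\,d\nu(z).$$
Let $\sigma_j(q)$ be the squared distance in $L^2(I)$ from $e^{iqs}$ to the polynomials of degree at most $j$. Then $c\min\{1,q^4\}\le\sigma_1\le\sigma_0\le1$, and $\sigma_j(q)\to1$ as $|q|\to\infty$. The operator $K$ has the symbol
$$K(k)=n\zeta\int J_0(a|k\times p|)^2\big[\sigma_0(k\cdot p)\,p\otimes p+2\sigma_1(k\cdot p)(\mathrm{Id}-p\otimes p)\big]d\varpi(p),$$
so that $0\le K(k)\le2\kappa^2$.

For a force $F$, we denote by $u=GF$ the solution of the nonlocal Brinkman system
$$-\Delta u+Ku+\nabla P=F,\qquad\nabla\cdot u=0\quad\text{in }\mathbb R^3 .$$
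Its symbol $G(k)$ is the inverse of the compression of $|k|^2+K(k)$ to $k^\perp$, extended by zero on $\mathbb Rk$. With the mobility $M_p=T_zGT_z^*$, the effective dissipation is
$$\mathcal D_{\rm eff}(E)=n\int\big(2\zeta\|U_p\|^2-\zeta^2\langle U_p,M_pU_p\rangle\big)\,d\varpi(p).$$

*The constant.* For $p\in S^2$ and $q\ne0$ let
$$N(p,q)=\int_{p'\ne\pm p}(2\,\mathrm{Id}-p'\otimes p')\,d\varpi(p')+\varpi(\{\pm p\})\big[\sigma_0(q)\,p\otimes p+2\sigma_1(q)(\mathrm{Id}-p\otimes p)\big].$$
For $0\ne\xi\perp p$ let $N_\xi$ be its compression to $\xi^\perp$. With Euler's constant $\gamma$ and the probability density $\mu(q)=\frac6\pi\big|\int_Ise^{-iqs}ds\big|^2$, we define
$$C_\varpi(p)=-2\gamma-\frac1{2\pi}\int_{\mathbb R}\int_{S^2\cap p^\perp}p\cdot\big(\ln N_\xi(p,q)\big)p\ d\xi\ \mu(q)\,dq .$$
This function is bounded, because $\sigma_1(q)\le N\le2$.

### 3.2 Main theorem

**Theorem 2.** *Assume (A1)–(A3) and let $|E|=1$.*

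*(i) The effective medium formula holds with the estimate*
$$|\mathcal D(E)-\mathcal D_{\rm eff}(E)|\le Cn\Big(\frac{\ln\Lambda}{\Lambda^3}+\frac{\sqrt\theta}\Lambda\Big).$$

*(ii) Uniformly in $n$ and $\varpi$,*
$$\Big|\mathcal D(E)-\frac{\pi n}{6\Lambda}\int(p\cdot Ep)^2d\varpi\Big|\le Cn\Big(\frac1{\Lambda^2}+\frac{\sqrt\theta}\Lambda\Big).$$

*(iii) Let $\varpi$ be fixed, and let $a\to0$, $n/\ln(1/a)\to\infty$ and $\theta\ln^2(1/a)\to0$. Then*
$$\mathcal D(E)=\frac{\pi n}3\int\frac{(p\cdot Ep)^2\,d\varpi(p)}{\ln(1/\phi)+\ln\ln(1/\phi)+C_\varpi(p)}+o\Big(\frac n{\ln^2(1/\phi)}\Big).$$

For isotropic or parallel fibres as in Remark 1, part (iii) covers the range $\ln(1/a)\ll n\ll a^{-1}\ln^{-2}(1/a)$. Part (ii) gives the leading term whenever $a\to0$ and $na\to0$.

**Remark 3.** For isotropic and for parallel fibres we obtain, respectively,
$$C_\varpi=-2\gamma-\ln\tfrac53\approx-1.67,\qquad C_\varpi=-2\gamma-\int\mu\ln\sigma_0\,dq\approx-0.84 .$$
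The values usually quoted from [17] for cylinders are $-0.66$ and $0.16$. Both exceed ours by about $1$. We have not traced the origin of this difference, and our proof does not use the calculation in [17].

## 4 A priori estimates for the effective medium

From now on $|E|=1$. We use the norms $\|u\|_K^2=\langle Ku,u\rangle$ and $\|F\|_G^2=\langle F,GF\rangle$. On divergence-free fields, $\|\cdot\|_G$ is dual to $(\|\nabla u\|^2+\|u\|_K^2)^{1/2}$.

Let $G_S(k)=|k|^{-2}\mathrm{Id}-|k|^{-4}k\otimes k$ be the Stokes symbol, and put $\|F\|_*^2=\langle F,G_SF\rangle$. Then $\|F\|_G\le\|F\|_*$, and the definition of $G$ gives
$$\|F-KGF\|_*^2=\|\nabla GF\|^2=\|F\|_G^2-\|GF\|_K^2,\tag{4}$$
$$|G-G_S|\le\min\{|k|^{-2},2\kappa^2|k|^{-4}\},\qquad GKG\le G.\tag{5}$$

The first lemma expresses the screening. It holds even though $K$ degenerates on a plane when the fibres are parallel.

**Lemma 4.** *For $h\in L^2(I)^3$, $p\in S^2$ and $0<\eta\le1$,*
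$$\int_{|k|<\eta\kappa}|\hat h(k\cdot p)|^2|G(k)|\,dk\le C\eta^{2/5}\|h\|^2 .$$

*Proof.* We have $|\hat h|\le\|h\|$ and $|G|\le|k|^{-2}$, which settles the case $\kappa=1$. Let $\kappa>1$ and $\bar\sigma(k)=\int\sigma_1(k\cdot p')\,d\varpi(p')$. Since $a\kappa\le1$, we have $K(k)\ge\frac12\kappa^2\bar\sigma(k)$ for $|k|\le\kappa$.

Let $t_0$ be a small universal constant. If $\bar\sigma(k)<t\le t_0$, then $|k\cdot p'|\le Ct^{1/4}$ on a set of $\varpi$-measure at least $\frac12$. Fubini's theorem yields
$$\big|\{|k|<r:\ \bar\sigma(k)<t\}\big|\le Cr^2t^{1/4}.\tag{6}$$
On the shell $r/2<|k|<r$, the set $\{\bar\sigma<t\}$ therefore contributes at most $Ct^{1/4}\|h\|^2$. By Plancherel's theorem its complement contributes at most $Cr^2\|h\|^2/(\kappa^2t)$. Choose $t=t_0(r/\kappa)^{8/5}$ and sum over $r=2^{-j}\eta\kappa$. ∎

**Lemma 5.** *For $h\in L^2(I)^3$ we have*
$$\|T_z^*h\|_*^2\le C\Lambda\|h\|^2,\qquad\|GT_z^*h\|_K^2\le C\|h\|^2,\qquad\|T_z^*h\|_G^2\le\langle h,Z_p^{-1}h\rangle+C\|h\|^2,\tag{7}$$
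$$\|M_ph-Z_p^{-1}h\|^2\le C\int\ln^2(2+|q|)\,|\hat h(q)|^2dq.\tag{8}$$
*In particular,*
$$\|A_zu\|_*^2\le C\langle A_zu,u\rangle.\tag{9}$$

*Proof.* For the uniform probability measure $\lambda_z$ on the lateral surface of $B_z$,
$$\sup_{y}\int\frac{d\lambda_z(y')}{|y-y'|}\le C\ln\frac1a\le C\Lambda.\tag{10}$$
The kernel of $G_S$ is bounded by $C/|y|$. Schur's test gives the first bound in (7), and hence (9). The second bound follows from Lemma 4 and (5) for $|k|<\kappa$, and from $|GKG|\le2\kappa^2|k|^{-4}$ for $|k|>\kappa$.

For the same reasons, $M_p$ differs by an operator of norm $O(1)$ from the convolution on $I$ with symbol
$$\frac1{4\pi^2}\int_{\xi\perp p,\ |qp+\xi|>\kappa}J_0(a|\xi|)^2G_S(qp+\xi)\,d\xi .$$
Put $t=\kappa+|q|$. The regions $|\xi|<t$ and $|\xi|>1/a$ contribute $O(1)$, the latter because $J_0(r)^2\le C/r$. In between, $J_0^2=1+O(a|\xi|)$ and $G_S(qp+\xi)=G_S(\xi)+O(t|\xi|^{-3})$. The angular mean of $|\xi|^2G_S(\xi)$ is $\frac12(\mathrm{Id}+p\otimes p)=\zeta Z_p^{-1}$. So the symbol equals
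$$\Lambda^{-1}\ln_+\big(1/(at)\big)\,Z_p^{-1}+O(1).$$
By (2), the logarithm lies between $\Lambda-C\ln(2+|q|)$ and $\Lambda+C$. This proves the remaining assertions. ∎

We introduce the intermediate length
$$\rho=\kappa^{-1}\Lambda^{-10},\qquad\text{so that}\qquad\ln(\rho/a)=\Lambda+O(\ln\Lambda),\quad n\rho^2\le\Lambda^{-19}.$$

**Lemma 6.** *Let $I_{zz'}$ be the set of $s\in I$ for which $x+sp$ lies within $2\rho$ of the axis of $B_{z'}$. Then*
$$|\langle T_z^*h,GT_{z'}^*h'\rangle|\le C\ln\Lambda\,\|h\|\|h'\|+C\Lambda\|h\|_{L^2(I_{zz'})}\|h'\|_{L^2(I_{z'z})}.$$

*Proof.* Let $\Gamma$ be the kernel of $G_S$, cut off smoothly to $|y|<\rho$. By (10), its contribution is bounded by the second term. By scaling, $|\hat\Gamma|\le C\rho^2$ and $|G_S-\hat\Gamma|\le C\min\{|k|^{-2},\rho^{-2}|k|^{-4}\}$. Lemma 4 and (5) now give
$$\int|\hat h(k\cdot p)|^2|G-\hat\Gamma|\,dk\le C\ln\frac1{\kappa\rho}\,\|h\|^2 .$$
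We conclude with the Cauchy–Schwarz inequality. ∎

Next we define the field of a single fibre. Let $\vartheta\in C_c^\infty(I)$ be an even cut-off function, equal to $1$ except within $\Lambda^{-4}$ of the end points, with $|\vartheta^{(j)}|\le C\Lambda^{4j}$ for $j\le2$. Set
$$f_p=\zeta\vartheta U_p,\qquad W_z=GT_z^*f_p .$$
Then $\Pi_pf_p=f_p$, and
$$\|f_p-\zeta U_p\|\le C\zeta\Lambda^{-2},\qquad|\hat f_p(q)|\le C\zeta\min\{1,|q|^{-1},\Lambda^4q^{-2}\}.\tag{11}$$

For a translation covariant family of fields $F(z_1,\dots,z_m)$ we define the norm per fibre
$$[F]^2=\int\|F(z_1,\dots,z_{m-1},(0,p))\|^2\,d\nu^{\otimes(m-1)}\,d\varpi(p),$$
and likewise $[F]_*$, $[F]_G$ and $[F]_K$. It does not matter which fibre is placed at the origin. We abbreviate
$$\mathfrak m=[T^*f]_G^2,\qquad\mathfrak b=[W]_K^2,\qquad\mathfrak j=2\int\langle f_p,U_p\rangle\,d\varpi-\mathfrak m,\qquad\delta=\zeta^3\ln\Lambda+\sqrt\theta\,\zeta .$$
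From (4), (11) and Lemma 5 we obtain
$$\|T_z^*f_p\|_G^2\le C\zeta,\qquad\mathfrak b\le C\zeta^2,\qquad[\nabla W]^2=\mathfrak m-\mathfrak b,\qquad\|U_p-\Pi_pM_pf_p\|\le C\zeta.\tag{12}$$

**Lemma 7.** *We have $|W_z|+\kappa^{-2}|KW_z|\le C\Lambda$ in $\mathbb R^3$, $\ |\nabla W_z|\le C\kappa\Lambda^4$ in $B_z$, and $n[W]^2\le C$.*

*Proof.* **Step 1.** The integral of $|J_0(a|\xi|)|/(q^2+|\xi|^2)$ over $p^\perp$ is at most $C\ln(2+1/(a|q|))$. With (11) this gives $\|\hat W_z\|_{L^1}\le C\Lambda$, and hence the first assertion.

**Step 2.** Split $G=|k|^{-2}\mathrm{Id}-|k|^{-4}k\otimes k+(G-G_S)$. By (5), the last part contributes at most $C\kappa\|\hat f_p\|_{L^1}\le C\kappa$ to $\nabla W_z$. Since $f_p$ is parallel to $p$, the second part contributes a convolution of $T_z^*f_p'$ with a kernel of order $1/|y|$. By (10), this is at most $C\Lambda^4$.

The first part gives the Newtonian potential $u$ of $T_z^*f_p$. By (10), $|\partial_su|\le C\Lambda^4$ and $|\partial_s^2u|\le C\Lambda^8$. In $B_z$ the function $u$ is harmonic and depends only on $s$ and the distance $r$ to the axis. Hence $\partial_r(r\partial_ru)=-r\partial_s^2u$, and $|\partial_ru|\le Ca\Lambda^8\le C$.

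**Step 3.** The region $|k|>\kappa$ contributes at most $Cn\zeta^2/\kappa^2\le C\zeta$ to $n[W]^2$. If $\kappa>1$, the same holds for $\{|k|<\kappa,\ \bar\sigma\ge t_0\}$, where $|G|\le C\kappa^{-2}$.

On the remaining set we use $f_p=\Pi_pf_p$ and the Cauchy–Schwarz inequality. They give
$$n\int\big|\widehat{T_z^*f_p}(k)\cdot\bar b\big|^2d\varpi\le C\zeta\,K(k)b\cdot\bar b\qquad\text{for all }b\in\mathbb C^3 .$$
Thus $n\int|\hat W_z|^2d\varpi\le C\zeta\operatorname{tr}(GKG)\le C\zeta|k|^{-2}$. The unit ball contributes $C\zeta$. By (6), so does each of the $O(\Lambda)$ dyadic shells between $1$ and $\kappa$. ∎

**Convention.** The fields $GF$ decay slowly. Whenever $G$ is used to build a random field, we replace it by $\chi_0(k/\epsilon)G(k)$. Here $\chi_0$ is smooth and even, $0\le\chi_0\le1$, $\chi_0=0$ near $0$, and $\chi_0=1$ for $|k|\ge1$.

All derivatives of $K$ are bounded, so this operator maps $H^{-1}$ to $H^1$ with every polynomial weight. The resulting fields decay rapidly and have integral zero. Together with (A3), this makes all series below absolutely convergent. The factor $\chi_0$ increases none of the Hilbert norms above, and the regularized $W_z$ converges to $W_z$ in $H^1\cap W^{1,\infty}$.

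Each application of $G$ has its own parameter $\epsilon$. These are sent to zero in the final deterministic inequalities, in the reverse order of their introduction. The errors in (4) then vanish by dominated convergence in $k$. We omit $\epsilon$ from the notation.

## 5 The upper bound

We use the compensated sums $S_m$ and the reduced Palm expectations $\mathbb E_z$ from Appendix B.

**Proposition 8.** $\mathcal D(E)\le n(\mathfrak j+C\delta)$.

*Proof.* **Step 1** *(The test field).* Let $v=\sum_{z\in\omega}W_z=S_1(W)$. For $z\in\omega$ let $R_z$ be the rigid motion without spin about $p$ such that $T_zR_z=(1-\Pi_p)(sEp+T_zv)$. In $B_z$ put
$$\psi_z=R_z-E(\cdot-x)-v .$$
Then $\psi_z$ is divergence-free, and
$$T_z\psi_z=U_p-\Pi_pT_zv,\qquad|\nabla R_z|\le C(1+\|T_zv\|).$$

Divide $I$ into cells of equal length in $[\rho,2\rho]$. A cell is *blocked* if it is the first or the last one, or if the axis of another fibre comes within $4\rho$ of the corresponding piece of the axis of $B_z$. Let $e_z$ be the extension of $\psi_z$ from Lemma 11.

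By (A1) and the definition of the blocked cells, the $e_z$ have disjoint supports, and $e_z$ vanishes on all other fibres. Hence $w=v+\sum_ze_z$ is admissible. Campbell's formula gives
$$\mathbb E|\nabla w|^2=\mathbb E|\nabla v|^2+n\int\mathbb E_z\big(2\langle\nabla v,\nabla e_z\rangle+\|\nabla e_z\|^2\big)\,d\varpi.\tag{13}$$
By Lemma 12 and (12),
$$\mathbb E|\nabla v|^2\le n(\mathfrak m-\mathfrak b+C\delta).\tag{14}$$

**Step 2** *(Cost of the extension).* Given a fibre at $z$, we have $v=W_z+S_1(W)$, where the sum runs over the other fibres. Lemmas 7 and 13 give the pointwise bounds
$$\mathbb E_z\big(|v|^2+\kappa^{-4}|Kv|^2\big)\le C\Lambda^2\ \text{ in }\mathbb R^3,\qquad\mathbb E_z|\nabla v|^2\le C\kappa^2\Lambda^8\ \text{ in }B_z.\tag{15}$$
Therefore $(\rho/a)^2\,\mathbb E_z\|\nabla\psi_z\|_{L^2(B_z)}^2\le C\Lambda^{-12}$.

The fibres $z'$ which block a given interior cell form a set of $\nu$-measure at most $Cn\rho^2$. We sum over them and apply Lemma 13 with $z$ and $z'$ fixed. For every point $y$ this gives
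$$\mathbb E_z\big[\mathbf 1_{\{\text{the cell is blocked}\}}(1+|v(y)|^2)\big]\le Cn\rho^2\Lambda^2\le C\Lambda^{-17}.$$
The two end cells have total length at most $4\Lambda^{-10}$, and $|T_z\psi_z(s)|\le C(1+|T_zv(s)|+\|T_zv\|)$. Hence the quantity $X$ of Lemma 11 satisfies $\mathbb E_zX^2\le C\Lambda^{-8}$.

Next we write
$$T_z\psi_z=(U_p-\Pi_pM_pf_p)-\Pi_pT_zS_1(W).$$
The first term is deterministic and has norm at most $C\zeta$. The first and second moments of the other term are bounded by Lemma 13. Since $\iint\langle A_zW_{z'},W_{z'}\rangle\,d\nu(z')\,d\varpi(p)=\mathfrak b$, we find
$$\int\mathbb E_z\|Z_p^{1/2}T_z\psi_z\|^2d\varpi\le\mathfrak b+C\zeta^3+C\sqrt\theta\,\zeta^2 .$$
Lemma 11 and $\mathfrak b\le C\zeta^2$ now yield
$$\int\mathbb E_z\|\nabla e_z\|^2d\varpi\le\mathfrak b+C\delta,\qquad\int\mathbb E_z\|e_z\|^2d\varpi\le C\rho^2.\tag{16}$$

**Step 3** *(The mixed term).* Testing the Brinkman system with $e_z$ gives
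$$\langle\nabla v,\nabla e_z\rangle=\langle f_p,U_p\rangle-\langle f_p,M_pf_p\rangle-\langle f_p,T_zS_1(W)\rangle-\langle Kv,e_z\rangle .$$
The regularization adds to each $KW_{z'}$ a term which tends to zero in $L^2\cap L^\infty$, and which is estimated together with it.

The expectation of the third term is $\int\langle f_p,T_zW_{z'}\rangle c_2(z,z')\,d\nu(z')$. It is $O(\theta\zeta)$, because $|\langle f_p,T_zW_{z'}\rangle|\le C\zeta$ by (12). The support of $e_z$ lies in a fixed tube of volume $C\rho^2$. By (15) and (16), the last term therefore contributes at most $C\kappa^2\rho^2\Lambda\le C\delta$. Thus
$$\int\mathbb E_z\langle\nabla v,\nabla e_z\rangle\,d\varpi\le\int\langle f_p,U_p\rangle\,d\varpi-\mathfrak m+C\delta .$$
We insert this, (14) and (16) into (13). The terms $\mathfrak b$ cancel, and the claim follows. ∎

## 6 The lower bound

We test (3) with line forces. The forces $f_p$ alone would only give the dilute logarithm $\ln(1/a)$. To capture the screening, each fibre must also react to the flow created by the others.

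**Proposition 9.** $\mathcal D(E)\ge n(\mathfrak j-C\delta)$.

*Proof.* **Step 1** *(The test forces).* With the contraction $\mathsf C$ from Appendix B, define
$$h_{zz'}=Z_p\Pi_pT_zW_{z'},\qquad V_{zz'}=GT_z^*h_{zz'},\qquad F_3(z,z',z'')=A_zV_{z'z''},\qquad W'=G\,\mathsf CF_3 .$$
On the fibre $z\in\omega$ we place the force
$$f^z=f_p-Z_p\Pi_pT_z\big(S_1^z(W+W')-S_2^z(V)\big),$$
where the superscript on $S_m$ means that $z$ is removed from $\omega$. By (21), up to a deterministic term,
$$\sum_{z\in\omega}T_z^*f^z=S_1(F_1)+S_2(F_2)+S_3(F_3),\tag{17}$$
where
$$F_1+\mathsf CF_3=(1-KG)(T^*f+\mathsf CF_3),\qquad F_2(z,z')=-(1-KG)A_zW_{z'}-A_zW'_{z'} .$$

If $h=\Pi_ph$, then $\int_Ih=0$. So there is a unique gradient field $\tau_z[h]\in L^2(B_z)^{3\times3}$ with
$$\int_{B_z}\tau_z[h]:\nabla u=\langle h,T_zu\rangle\qquad\text{for all }u\in H^1(B_z)^3 .$$
The stress $\tau=\sum_z\tau_z[f^z]$ is stationary and square integrable. It has the expansion corresponding to (17), with kernels whose negative divergences are the $F_m$.

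Let $w$ be admissible. We apply Lemma 12 to $\int\tau:\Psi$ for test fields $\Psi$, and then Lemma 14. This gives $(\mathbb E\,\tau:\nabla w)^2\le n\mathcal V\,\mathbb E|\nabla w|^2$ with
$$\mathcal V=(1+C\sqrt\theta)\big([F_1+\mathsf CF_3]_*^2+2[F_2^{\rm sym}]_*^2+6[F_3]_*^2\big).$$
By (3) and Campbell's formula, $\mathbb E\,\tau:\nabla w=n\int\mathbb E_z\langle f^z,U_p\rangle\,d\varpi$. Hence
$$\mathbb E|\nabla w|^2\ge2n\int\mathbb E_z\langle f^z,U_p\rangle\,d\varpi-n\mathcal V.\tag{18}$$

**Step 2** *(Third and first order).* We have $[Z^{-1/2}h]^2=\mathfrak b$, so $[h]^2\le C\zeta^3$. From (9) and (7),
$$[F_3]_*^2\le C[V]_K^2\le C[h]^2\le C\zeta^3.\tag{19}$$

The kernel $\mathsf CF_3$ consists of three contractions. The one over $(z',z'')$ vanishes, because $V_{z'z''}$ has integral zero and $c_2$ is translation invariant. For the other two we note that, by (9),
$$|\langle F_3(z,z',z''),u\rangle|\le\|A_zu\|_*\|A_{z'}W_{z''}\|_*\le C\langle A_zu,u\rangle^{1/2}\langle A_{z'}W_{z''},W_{z''}\rangle^{1/2}.$$
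Integrate against $|c_2(z,z')|$ or $|c_2(z,z'')|$ and use Schur's test. The first factor produces $\|u\|_K$. The second one, squared and averaged over the remaining orientation, produces $\mathfrak b$. Together with (4) and (9) we obtain
$$[\mathsf CF_3]_G+[W']_K+[AW']_*\le C\theta\sqrt{\mathfrak b}\le C\theta\zeta.\tag{20}$$
Consequently $[F_1+\mathsf CF_3]_*^2\le\mathfrak m-\mathfrak b+C\delta$.

**Step 3** *(Second order).* By (4), $[(1-KG)(AW)^{\rm sym}]_*\le[(AW)^{\rm sym}]_G$. Moreover, with $z'=(0,p')$,
$$2[(AW)^{\rm sym}]_G^2=[T^*h]_G^2+\iint\langle T_z^*h_{zz'},GT_{z'}^*h_{z'z}\rangle\,d\nu(z)\,d\varpi(p').$$
By (7), the first term is at most $\mathfrak b+C\zeta^3$. Lemma 7 gives $|h_{zz'}|\le C$, and we have $\int|I_{zz'}|\,d\nu(z)\le Cn\rho^2$. So Lemma 6 bounds the second term by
$$C\ln\Lambda\,[h]^2+C\Lambda n\rho^2\le C\delta .$$
With (20) we get $2[F_2^{\rm sym}]_*^2\le\mathfrak b+C\delta$. Altogether $\mathcal V\le\mathfrak m+C\delta$.

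**Step 4** *(The work of the forces).* We have $|\langle U_p,Z_p\Pi_pT_zu\rangle|^2\le C\zeta\langle A_zu,u\rangle$, and the integral of $V$ against $c_2$ vanishes. Lemma 13, (19) and (20) imply
$$\int\big|\mathbb E_z\langle f^z-f_p,U_p\rangle\big|\,d\varpi\le C\sqrt{\theta\zeta}\,\big([W+W']_K+[V]_K\big)\le C\delta .$$
The claim follows from (18). ∎

## 7 Derivation of the effective law

By (7) and (11), $|n\mathfrak j-\mathcal D_{\rm eff}(E)|\le Cn\zeta^3$. Propositions 8 and 9 therefore prove Theorem 2 (i). Since $|\hat U_p(q)|\le C/(1+|q|)$, estimate (8) gives $\langle U_p,M_pU_p\rangle=\zeta^{-1}\|U_p\|^2+O(1)$. With $\|U_p\|^2=(p\cdot Ep)^2/12$ we obtain (ii). It remains to identify the term of order one.

**Lemma 10.** *In the situation of Theorem 2 (iii), for every $p$,*
$$2\pi\langle U_p,M_pU_p\rangle=\|U_p\|^2\big(\Lambda+\tfrac12C_\varpi(p)+o(1)\big).$$

*Proof.* Here $\kappa^2=n\zeta\to\infty$ and $a\kappa\to0$. Substituting $k=qp+\kappa\xi$ with $\xi\perp p$, we get
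$$2\pi\langle U_p,M_pU_p\rangle=\frac{\|U_p\|^2}{2\pi}\iint J_0(a\kappa|\xi|)^2\Big(\frac1{1+|\xi|^2}+d(q,\xi)\Big)d\xi\,\mu(q)\,dq,$$
where $d=\kappa^2\,p\cdot G(k)p-(1+|\xi|^2)^{-1}$. The classical expansion
$$\int_0^\infty\frac{J_0(tr)^2\,r\,dr}{1+r^2}=\ln\frac2t-\gamma+o(1)\qquad(t\to0)$$
shows that the first summand contributes $\|U_p\|^2(\Lambda-\gamma+o(1))$.

By Fubini's theorem, for almost every $\xi$ we have $\xi\cdot p'\ne0$ for $\varpi$-almost all $p'\ne\pm p$. For such $\xi$ it follows that $\kappa^{-2}K(k)\to N(p,q)$. Hence
$$d\to d_\infty:=p\cdot(|\xi|^2+N_\xi)^{-1}p-(1+|\xi|^2)^{-1}\qquad\text{almost everywhere.}$$

By Lemma 4, the region $|k|<\eta\kappa$ contributes $O(\eta^{2/5})$ to the integral of $|d|\mu$. Outside this region, (5) gives
$$|d|\le\frac{C_\eta}{1+|\xi|^2}\min\Big\{1,\frac{1+q^2}{1+|\xi|^2}\Big\},$$
which is integrable with respect to $\mu\,dq\,d\xi$. The function $d_\infty$ is also integrable, since $\sigma_1\le N\le2$. We may thus pass to the limit. The identity
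$$\int_0^\infty\Big(\frac1{r^2+\lambda}-\frac1{r^2+1}\Big)r\,dr=-\frac12\ln\lambda,$$
applied to the eigenvalues of $N_\xi$, completes the proof. ∎

By Lemma 10 and dominated convergence in $p$,
$$\mathcal D_{\rm eff}(E)=\frac{\pi n}{6\Lambda}\int(p\cdot Ep)^2\Big(1-\frac{C_\varpi(p)}{2\Lambda}\Big)d\varpi+o\Big(\frac n{\Lambda^2}\Big).$$
Here $2\Lambda=\ln(1/\phi)+\ln\ln(1/\phi)$, and the error in (i) is $o(n/\Lambda^2)$. This proves (iii) and finishes the proof of Theorem 2.

## 8 Conclusion

The stress in a weakly correlated suspension of slender fibres is determined by one fibre in a nonlocal Brinkman medium. The disturbance of this fibre is screened at the distance $1/\kappa$. In the semi-dilute regime this distance exceeds the fibre spacing $n^{-1/2}$ by a factor of order $\sqrt{\ln(1/\phi)}$, which explains the double logarithm in (1). The constant depends on the orientations through the friction of the surrounding fibres. For atoms of $\varpi$ it also reflects that parallel neighbours are partly dragged along.

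The result concerns the instantaneous response for given statistics. We do not show that a flow preserves (A1)–(A3). Nearly touching fibres and the concentrated regime $na\gtrsim1$ are also not covered by the asymptotic law.

## A An extension operator for thin fibres

We fix a fibre $B$ with coordinates $(s,y)$ and drop the indices $z$ and $p$. Let
$$B^+=\{|s|<\tfrac12+\tfrac a4,\ |y|<\tfrac54a\}.$$
Divide $I$ into cells $I_j$ of equal length in $[\rho,2\rho]$. Let $I_b$ be a union of cells, called blocked, which includes the first and the last one.

**Lemma 11.** *Every divergence-free $\psi\in H^1(B)^3$ has a divergence-free extension $e\in H^1(\mathbb R^3)^3$, linear in $\psi$, with support in $\overline{B^+}\cup\{|y|\le\rho,\ \operatorname{dist}(s,I\setminus I_b)\le\rho\}$, such that*
$$\|\nabla e\|\le\Big(1+C\frac{\ln\Lambda}\Lambda\Big)\|Z^{1/2}T\psi\|+CX,\qquad\|e\|\le C\rho\,(\|T\psi\|+X).$$
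*Here $X=\frac\rho a\|\nabla\psi\|_{L^2(B)}+\|T\psi\|_{L^2(I_b)}$.*

*Proof.* **Step 1** *(Extension on the scale $a$).* We first extend any divergence-free $u\in H^1(B)^3$ to a divergence-free $\mathcal Eu\in H^1_0(B^+)^3$ with
$$\|\nabla\mathcal Eu\|\le C\big(\|\nabla u\|_{L^2(B)}+a^{-1}\|u\|_{L^2(B)}\big).$$
Reflection and a cut-off give an extension $\tilde u$ with this bound. Let $\beta(y)$ be a bump function of scale $a$, supported in $a<|y|<\frac54a$, with integral $1$. Subtracting $\beta(y)\big(\int\tilde u(s,y')\cdot p\,dy'\big)p$ preserves the bound. The divergence of the new field vanishes in $B$ and has integral zero over each cross-section.

Now cut $B^+\setminus\overline B$ into pieces of length between $a$ and $2a$. After rescaling, these are uniformly Lipschitz domains. On such a domain every $L^2$-function with mean zero is the divergence of an $H^1_0$-field, which depends on it linearly and boundedly [8, Section III.3]. We remove the divergence piece by piece, as in the pressure estimate of [7].

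**Step 2** *(The reduced velocity).* Let $\bar\psi(s)$ be the mean of $\psi$ over the cross-section. The Poincaré and trace inequalities on discs give
$$a^{-1}\|\psi-\bar\psi\|_{L^2(B)}+\|T\psi-\bar\psi\|+a\|\bar\psi'\|\le C\|\nabla\psi\|_{L^2(B)} .$$
Let $\vartheta_j$ be a smooth partition of unity on $I$ of scale $\rho$, with $\vartheta_j$ supported within $\rho/2$ of $I_j$. Let $\psi_j$ be the mean of $\bar\psi$ over $I_j$, and put $m=\sum\vartheta_j\psi_j$, where the sum runs over the cells which are not blocked. Then $m\in C_c^\infty(I)^3$. Writing $m$ as the full sum minus the blocked terms, we find
$$\|m-\bar\psi\|+\rho\|m'\|+\rho^2\|m''\|\le C\big(\rho\|\bar\psi'\|+\|\bar\psi\|_{L^2(I_b)}\big)\le CX .$$

**Step 3** *(Logarithmic cut-off).* Let $t=\ln(|y|/a)$ and $\ell=\ln(\rho/a)$. Let $\chi(t)$ be the $C^{1,1}$-function with $\chi=1$ for $t\le0$ and $\chi=0$ for $t\ge\ell$, whose derivative equals $-1/(\ell-1)$ on $[1,\ell-1]$ and is affine on the two remaining unit intervals. With $m=m_\parallel p+m_\perp$ we set
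$$e^0=\operatorname{curl}\Big(\chi\,\big(\tfrac12m_\parallel p+m_\perp\big)\times y\Big).$$

Consider first the terms without derivatives of $m$. The axial component is $m_\parallel(\chi+\frac12\chi')$, and the transversal part has the stream function $\chi\,(m_\perp\times y)\cdot p$. Their Dirichlet integral over a cross-section equals
$$\big(2\pi m_\parallel^2+4\pi|m_\perp|^2\big)\int_0^\ell\big(\chi'+\tfrac12\chi''\big)^2dt\le\frac\Lambda\ell\Big(1+\frac C\ell\Big)\,m\cdot Zm .$$
All other terms in $\nabla e^0$ are bounded by $C(|m'|+\rho|m''|)$ and vanish for $|y|>\rho$. So their $L^2$-norm is at most $CX$. Moreover, $|e^0|\le C(|m|+\rho|m'|)$.

In $B$ we have $e^0=m+O(a|m'|)$ and $|\nabla e^0|\le C(|m'|+a|m''|)$. By Steps 1 and 2, $\|\nabla\mathcal E(\psi-e^0)\|\le CX$. Since $\ell=\Lambda+O(\ln\Lambda)$, the field $e=e^0+\mathcal E(\psi-e^0)$ has all the required properties. ∎

## B Sums over random fibres

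For a kernel $F(z_1,\dots,z_m)$ we define the compensated sum
$$S_m(F)=\sum_{J\subset\{1,\dots,m\}}(-1)^{m-|J|}\sum^{\ne}_{z_J\in\omega^J}\int F\prod_{i\notin J}d\nu(z_i),$$
where the inner sum runs over distinct points. It depends only on the symmetrization $F^{\rm sym}$. Separating the sets $J$ which contain the first index gives
$$\sum_{z\in\omega}S_m^z\big(F(z,\cdot)\big)=S_{m+1}(F)+S_m\Big(\int F(z,\cdot)\,d\nu(z)\Big).\tag{21}$$
For $m=3$ we define the contraction
$$\mathsf CF(z)=\iint\big(F(z,z_1,z_2)+F(z_1,z,z_2)+F(z_1,z_2,z)\big)\,c_2(z_1,z_2)\,d\nu(z_1)\,d\nu(z_2).$$
In the next two lemmas the kernels are real, bounded and rapidly decaying, and the norms are those of $L^2(\nu^{\otimes m})$. For statements involving only $S_1$, it suffices that $F\in L^1\cap L^2$. Note that (A2) implies $|c_m|\le C$.

**Lemma 12.** *We have*
$$\operatorname{Var}\sum_{m=1}^3S_m(F_m)\le(1+C\sqrt\theta)\big(\|F_1+\mathsf CF_3\|^2+2\|F_2^{\rm sym}\|^2+6\|F_3^{\rm sym}\|^2\big).$$

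*Proof.* We may assume that the kernels are symmetric. In a product $S_m(F)S_l(F')$ we sort the terms by the matching which records the coinciding points. We identify matched variables, take expectations, and express the $g_j$ through the $c_j$. This gives a sum of integrals
$$\int FF'\prod_{J\in\mathcal P}c_{|J|}$$
over matchings and partitions $\mathcal P$ of the remaining variables. The alternating signs cancel exactly those partitions in which an unmatched variable is a singleton.

Call a block *internal* if it consists of unmatched variables of one kernel. The terms in which an internal block exhausts a kernel add up to the product of the expectations. Any other internal block is a pair of variables of $F_3$, and integrating it out produces $\mathsf CF_3$. Hence the variance is the sum of all terms without internal blocks, with $F_1$ replaced by $F_1+\mathsf CF_3$.

The terms in which all variables are matched give $m!\int F_m^2g_m\le(1+\theta)\,m!\,\|F_m\|^2$. In any other term, fix the variables of one kernel and integrate $\prod|c_{|J|}|$ over the rest. By (A2), the result is at most $C$, and at most $C\theta$ if some variable is integrated. The latter happens for at least one of the two kernels. Schur's test bounds the term by $C\sqrt\theta\,\|F\|\|F'\|$. ∎

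The reduced Palm expectations are defined by
$$\mathbb E\sum_{z\in\omega}\Phi(z,\omega\setminus\{z\})=\int\mathbb E_z\Phi(z,\cdot)\,d\nu(z),$$
and in the same way $\mathbb E_{z,z'}$ for pairs, with total mass $g_2(z,z')$. When they are applied to a function of the whole suspension, the fixed fibres are put back.

**Lemma 13.** *We have*
$$\mathbb E_z|S_1(F)|^2\le(1+C\theta)\|F\|^2,\qquad\mathbb E_{z,z'}|S_1(F)|^2\le C\|F\|^2,$$
$$|\mathbb E_zS_1(F)|\le C\sqrt\theta\,\|F\|,\qquad\Big|\mathbb E_zS_2(F)-\iint Fc_2\,d\nu\,d\nu\Big|\le C\sqrt\theta\,\|F\| .$$

*Proof.* Let $Y$ stand for the fixed points, and omit the order of $g$. The second moment of $S_1(F)$ equals
$$\int F(z_1)^2g(Y,z_1)\,d\nu+\iint F(z_1)F(z_2)\big(g(Y,z_1,z_2)-g(Y,z_1)-g(Y,z_2)+g(Y)\big)\,d\nu\,d\nu .$$
The bracket is the sum over those partitions in which neither $z_1$ nor $z_2$ is a singleton. Its absolute integral in either variable is at most $C\theta$, so Schur's test applies.

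The two expressions in the second line are the integrals of $F$ against $c_2(z,z_1)$ and against $c_2(z,z_1)c_2(z,z_2)+c_3(z,z_1,z_2)$. Both functions have $L^2$-norm at most $C\sqrt\theta$. ∎

**Lemma 14.** *Let $\tau$ be a stationary square integrable matrix field. Let $t_\alpha\in L^2(\mathbb R^3)^{3\times3}$ be a square integrable family on some measure space, and suppose that for all test fields $\Psi$*
$$\operatorname{Var}\int\tau:\Psi\le\iint\Big|\int t_\alpha(y-x):\Psi(y)\,dy\Big|^2dx\,d\alpha .$$
*Then every admissible $w$ satisfies*
$$(\mathbb E\,\tau:\nabla w)^2\le\mathbb E|\nabla w|^2\int\|\nabla\cdot t_\alpha\|_*^2\,d\alpha .$$

*Proof.* By the hypothesis, the matrix-valued spectral measure of $\tau-\mathbb E\tau$ is bounded by $(2\pi)^{-3}\int\hat t_\alpha\otimes\overline{\hat t_\alpha}\,d\alpha\,dk$. Let $Q(k)$ be the orthogonal projection onto $\{b\otimes k:\ b\perp k\}$. It acts on stationary fields through the spectral theorem for the translation group.

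Since $\nabla w$ is a trace-free gradient with mean zero, $Q\nabla w=\nabla w$. Hence $\mathbb E\,\tau:\nabla w=\mathbb E\,Q(\tau-\mathbb E\tau):\nabla w$. Finally,
$$\mathbb E|Q(\tau-\mathbb E\tau)|^2\le(2\pi)^{-3}\iint|Q(k)\hat t_\alpha(k)|^2\,dk\,d\alpha=\int\|\nabla\cdot t_\alpha\|_*^2\,d\alpha,$$
and the Cauchy–Schwarz inequality gives the claim. ∎
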